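\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nrm}{\operatorname{N}}
\newcommand{\cre}{\operatorname{Cor}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\homo}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
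\newcommand{\reg}{\operatorname{reg}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title[Infinite torsion in zero-cycles]
{Infinite torsion in zero-cycles on abelian varieties \\
and products of curves over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Chow group of zero-cycles of an abelian variety
over a $p$-adic field can have infinite $l$-primary torsion
for every prime $l$, in any dimension $\geq 3$.
The same happens for the product of an elliptic curve
and a curve of genus two.
In particular, Merkurjev's theorem on the torsion of $K_2$
of a local field does not extend to Somekawa's $K$-group
of two abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$.
To a smooth projective geometrically connected variety $X$ over $k$
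we attach the Albanese kernel
\[ T(X) = \ker[\, CH_0(X)^{\deg 0} \to \Alb_X(k) \,]. \]
As $\Alb_X(k)$ has finite torsion,
the torsion subgroup of $CH_0(X)$ is finite
if and only if that of $T(X)$ is.

\subsection{Abelian varieties}
Whether $CH_0(X)$ has finite torsion is one of the basic questions
on zero-cycles over a local field (see \cite{ct}).
The answer is affirmative for curves,
and for surfaces with $H^2(X, \mathcal{O}_X)=0$ \cite{ctr}.
Asakura and Saito \cite{as} gave a negative answer
for suitable surfaces of degree $\geq 5$ in $\mathbb{P}^3$,
by producing infinite $l$-primary torsion for $l \neq p$.
Asakura \cite{asakura} later found quintic surfaces
with infinite $p$-primary torsion.
For abelian varieties, infinite torsion was known to occur
among cycles of positive dimension \cite{rosen},
but to our knowledge the question for zero-cycles has remained open.
Our first result answers it.

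We call a polarized abelian variety of dimension $g$ over $k$
{\it generic} if its field of moduli has
transcendence degree $g(g+1)/2$ over $\Q$.
For any abelian variety $A$ over $k$, let $V^\mu A \subset V_p A$
be the subspace of vectors on which some open subgroup
of the inertia group acts by the cyclotomic character, and put
\[ f(A) = \dim V^\mu A. \]
If $A$ has semi-stable reduction, then $f(A)$ is at least
the sum of the toric rank of the special fiber and
the $p$-rank of its abelian part.

\begin{theorem}\label{abelian}
Let $A$ be a generic polarized abelian variety
of dimension $g \geq 3$ over $k$.

\noindent
(i) $CH_0(A)$ has a subgroup isomorphic to $(\Q_p/\Z_p)^{\oplus r}$,
where $r = [k:\Q_p] \binom{f(A)}{2}$.

\noindent
(ii) Suppose that $A$ has good reduction,
and let $\rho$ be the Picard number of the special fiber.
Then $\rho \geq g$, and for every prime $l \neq p$
the $l$-primary torsion subgroup of $CH_0(A)$ has a quotient
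isomorphic to $(\Q_l/\Z_l)^{\oplus (\rho-1)}$.
\end{theorem}

\subsection{Products of curves}
Let $C_1, C_2$ be smooth projective geometrically connected
curves over $k$, of genera $g_1, g_2 \geq 1$
and with Jacobian varieties $J_1, J_2$.
When both curves have a $k$-rational point,
Raskind and Spiess \cite{rs} identified $T(C_1 \times C_2)$
with the Milnor $K$-group $K(k; J_1, J_2)$ of Somekawa \cite{somekawa}.
They proved that it is the direct sum of a finite group
and a divisible group if $J_1$ and $J_2$ have split semi-ordinary reduction.
This is the analogue of Moore's theorem for
$K(k; \mathbb{G}_m, \mathbb{G}_m) = K_2(k)$.
Merkurjev \cite{merkurjev} showed that the divisible part of $K_2(k)$
is {\it uniquely} divisible, and one is led to ask the same
for $K(k; J_1, J_2)$.
In favor of this, Spiess \cite{spiess} proved the finiteness
of the prime-to-$p$ torsion
for a product of two elliptic curves with good reduction ($p$ odd).
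The next theorem shows that finiteness fails
as soon as one of the curves has genus two.

We call the pair $(C_1, C_2)$ {\it generic} if it maps to
the generic point of the $\Q$-scheme $M_{g_1} \times M_{g_2}$.
(Here $M_g$ is the coarse moduli scheme of curves of genus $g$,
and $M_1$ is the $j$-line.)

\begin{theorem}\label{curves}
Let $(C_1, C_2)$ be a generic pair over $k$
with $g_1 \geq 2$ and $g_2 \geq 1$, and let $X = C_1 \times C_2$.

\noindent
(i) $CH_0(X)$ has a subgroup isomorphic to $(\Q_p/\Z_p)^{\oplus r}$,
where $r = [k:\Q_p] f(J_1) f(J_2)$.

\noindent
(ii) Suppose that $C_1$ and $C_2$ have good reduction,
and let $h$ be the rank of the group of homomorphisms
between the reductions of $J_1$ and $J_2$.
Then $CH_0(X)$ has a subgroup isomorphic to
$(\Q_l/\Z_l)^{\oplus h}$ for every prime $l \neq p$.
\end{theorem}

\begin{corollary}\label{existence}
Let $p$ be any prime.

\noindent
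(i) For every $g \geq 3$, there is a principally polarized
abelian variety $A$ of dimension $g$ over $\Q_p$,
with good ordinary reduction,
such that $CH_0(A)$ has infinite $l$-primary torsion for all primes $l$.

\noindent
(ii) For all $g_1 \geq 2$ and $g_2 \geq 1$, there are curves
$C_1, C_2$ of these genera over $\Q_p$ such that
$T(C_1 \times C_2)$ contains $\Q_p/\Z_p$.

\noindent
(iii) If $p$ is odd, there are an abelian surface $J$ and
an elliptic curve $E$ over $\Q_p$, both with good reduction,
such that $K(\Q_p; J, E)$ contains $\Q/\Z$.
\end{corollary}

\begin{remark}
(i) A generic variety does not descend to a number field.
Our method says nothing about varieties that do.

\noindent
(ii) We do not know whether the $p$-primary torsion is infinite
when the number $r$ in Theorem \ref{abelian} or \ref{curves} is zero,
for example in the case of supersingular reduction.
\end{remark}

\subsection{Norms of symbols and the regulator}\label{ingredients}
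We follow the plan of Asakura and Saito \cite{as}:
a torsion cycle is shown to be non-zero
by combining a local cohomology class with
the vanishing of a regulator map on $CH^d(X, 1)$.
For $l = p$, we obtain the cycles as norms of symbols $\{a, b\}$
in which $a$ is a torsion point.
Let $A, B$ be abelian varieties over $k$. We write
\[ \Sigma(A, B) \subset H^1(k, T_p A \otimes T_p B \otimes \Q_p/\Z_p) \]
for the subgroup generated by the classes $\cre_{L/k}(a \cup \delta b)$.
Here $L/k$ is a finite extension, $a \in A(L)\{p\}$, $b \in B(L)$,
and $\delta: B(L) \to H^1(L, T_p B)$ is the Kummer map.

\begin{proposition}\label{norm}
Let $q: V_p A \otimes V_p B \to V$ be a split surjection
of $G_k$-representations.
Put $T = q(T_p A \otimes T_p B)$ and
$m = \dim q(V^\mu A \otimes V^\mu B)$.
Then the image of $\Sigma(A, B)$ in $H^1(k, V/T)$
contains $(\Q_p/\Z_p)^{\oplus m [k:\Q_p]}$.
\end{proposition}

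Now let $X$ be either a polarized abelian variety $A$
or a product $C_1 \times C_2$, and put $d = \dim X$.
By the Poincar\'e duality, $H^{2d-2}(\bar{X}, \Q_l(d))$ has the quotient
\begin{equation}\label{defV}
V_X = (\textstyle\bigwedge^2 V_l A)/\Q_l(1)
\qquad \text{or} \qquad
V_X = V_l J_1 \otimes V_l J_2
\end{equation}
respectively.
The line $\Q_l(1)$ is the one defined by
the $(d-1)$-st power of the polarization.

\begin{proposition}\label{vanishing}
Let $X$ be as in Theorem \ref{abelian} or Theorem \ref{curves}.
For every prime $l$, the regulator map
$\reg_l: CH^d(X, 1) \to H^1(k, V_X)$ is zero.
\end{proposition}

In \S \ref{review} we recall the definition of $\reg_l$
and deduce the theorems from the two propositions.
Proposition \ref{norm} is proved in \S \ref{localsection}
by the Tate duality and the exponential map of Bloch and Kato.
The construction of $\Sigma(A, B)$ is modeled on
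Soul\'e's twisting of units by roots of unity \cite{soule}.

Proposition \ref{vanishing} is proved in \S \ref{fgsection}
by the infinitesimal method of Griffiths, Green, Voisin and Nori
(see \cite{nori}).
Related vanishing theorems over $\C$ are due to
Collino \cite{collino} and Green-Griffiths \cite{gg}
for $K_2$ of a general curve,
and to Chen-Lewis \cite{cl} for $K_1$ of
a product of general curves of large genera.
We prove all that we need of this kind.
Corollary \ref{existence} is proved in \S \ref{examples}.

\subsection{Conventions}
Throughout, $k$ is a finite extension of $\Q_p$
with algebraic closure $\bar{k}$ and absolute Galois group $G_k$.
We put $\bar{X} = X \times_k \bar{k}$.
Cohomology of a scheme is \'etale cohomology unless otherwise indicated,
and Galois cohomology is continuous.
For an abelian variety $A$, we write $T_l A$ for the Tate module
and $V_l A = T_l A \otimes \Q_l$.

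For an abelian group $M$, we write $M\{l\}$ for
its $l$-primary torsion subgroup.
An $l$-primary torsion group is {\it of cofinite type}
if it is the direct sum of a finite group and
$(\Q_l/\Z_l)^{\oplus r}$ for some integer $r$, called its corank.

\section{Review of torsion zero-cycles}\label{review}

In this section, $X$ is a polarized abelian variety or
a product of two curves.
In particular, $H^*(\bar{X}, \Z_l)$ is torsion free.

\subsection{Higher Chow groups}
For a coefficient group $R$, we abbreviate the motivic cohomology group
$H^{2d-1}_{\mathcal{M}}(X, R(d))$ to $H_1(X, R)$.
Thus $H_1(X, \Z) = CH^d(X, 1)$, and there is an exact sequence
\begin{equation}\label{bockstein}
0 \to CH^d(X, 1) \otimes \Q_l/\Z_l \to H_1(X, \Q_l/\Z_l)
\to CH_0(X)\{l\} \to 0.
\end{equation}
We use the cycle map from motivic to \'etale cohomology,
which is compatible with products, pull-backs and
projective push-forwards (see \cite{gl}).

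The module $H^{2d-1}(\bar{X}, \Z_l(d)) = T_l \Alb_X$
has no non-zero $G_k$-invariants.
Therefore the class of any $z \in CH^d(X, 1)$ vanishes on $\bar{X}$,
and the Hochschild-Serre spectral sequence attaches to $z$ an element of
$H^1(k, H^{2d-2}(\bar{X}, \Z_l(d)))$.
Its image in $H^1(k, V_X)$ is $\reg_l(z)$.

Let $T_X \subset V_X$ be the image of $H^{2d-2}(\bar{X}, \Z_l(d))$, and put
\[ N(X) = \ker[\, H_1(X, \Q_l/\Z_l) \to
   H^{2d-1}(\bar{X}, \Q_l/\Z_l(d)) \,]. \]
The same spectral sequence gives a homomorphism
$c: N(X) \to H^1(k, V_X/T_X)$.

\begin{lemma}\label{factor}
If $\reg_l = 0$, then $c$ factors through
the image of $N(X)$ in $CH_0(X)\{l\}$.
\end{lemma}
\begin{proof}
The first term of \eqref{bockstein} lies in $N(X)$,
and the restriction of $c$ to it factors through
$H^1(k, T_X) \otimes \Q_l/\Z_l$.
By assumption, the class in $H^1(k, T_X)$ of any $z \in CH^d(X, 1)$
is torsion. Hence $c(z \otimes x) = 0$ for all $x \in \Q_l/\Z_l$.
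\end{proof}

If $X$ is a surface, the Merkurjev-Suslin theorem implies that
\[ H_1(X, \Q_l/\Z_l) \to H^3(X, \Q_l/\Z_l(2)) \]
is injective (see \cite{suslin}).
The target is of cofinite type because $k$ is a $p$-adic field.
Hence so are $N(X)$ and $CH_0(X)\{l\}$.

\subsection{Torsion symbols}\label{symbols}
We take $l = p$.

\begin{lemma}\label{symbollemma}
Let $X = C_1 \times C_2$.
There is an integer $e > 0$ such that
$c(N(X))$ contains $e \Sigma(J_1, J_2)$.
\end{lemma}
\begin{proof}
Let $e_i$ be the degree of a closed point of $C_i$, and put $e = e_1 e_2$.
Take a finite extension $L/k$, a point $a \in J_1(L)$ killed by $p^n$,
and a point $b \in J_2(L)$.
The obstruction to representing a point of $J_i(L)$ by a divisor
over $L$ is killed by $e_i$.
Hence $e_1 a$ is the image of some
\[ \alpha \in H^1(C_{1, L}, \mu_{p^n})
   = H^1_{\mathcal{M}}(C_{1, L}, \Z/p^n(1)), \]
and $e_2 b$ is the class of a divisor $D$ of degree zero on $C_{2, L}$.
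The class of $D$ in $H^2(C_{2, L}, \mu_{p^n})$ vanishes over $\bar{k}$,
and its image in $H^1(L, T_p J_2/p^n)$ is $\pm e_2 \delta b$.
Since the Hochschild-Serre spectral sequence is multiplicative,
the external product $\alpha \times D \in H_1(X_L, \Z/p^n)$
defines an element of $N(X_L)$ which $c$ maps to $\pm e\, a \cup \delta b$.
Its push-forward to $X$ is mapped to $\pm e \cre_{L/k}(a \cup \delta b)$.
\end{proof}

\vspace{2mm}
\noindent
{\it Proof of Theorems \ref{abelian} (i) and \ref{curves} (i),
assuming Propositions \ref{norm} and \ref{vanishing}.}
We first choose a product of two curves $Z = C_1 \times C_2$
and a morphism $s: Z \to X$.
For Theorem \ref{curves}, we take the identity of $X$.
For Theorem \ref{abelian}, we take for $C_1 = C_2$
a smooth complete intersection of ample divisors on $A$,
and for $s$ the addition map.
In both cases $s_*$ induces a map
\[ q: V_p J_1 \otimes V_p J_2 \to V_X. \]
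In the first case, $q$ is the identity,
and the number $m$ of Proposition \ref{norm} is $f(J_1) f(J_2)$.
In the second case, $q$ is induced by the surjections $J_i \to A$
and the exterior product.
It is a split surjection by the Poincar\'e reducibility
and the Lefschetz decomposition.
The split surjection $V_p J_i \to V_p A$ maps $V^\mu J_i$ onto $V^\mu A$,
and the action of inertia shows that
$\bigwedge^2 V^\mu A$ meets $\Q_p(1)$ trivially.
Hence $m = \binom{f(A)}{2}$. In both cases $r = m [k:\Q_p]$.

The elements of $N(Z)$ constructed in Lemma \ref{symbollemma}
have their classes in the K\"unneth summand
$H^1(k, T_p J_1 \otimes T_p J_2 \otimes \Q_p/\Z_p)$,
and $q(T_p J_1 \otimes T_p J_2)$ has finite index in $T_X$.
Proposition \ref{norm} therefore shows that
$c(s_* N(Z))$ has corank at least $r$.
As $N(Z)$ is of cofinite type, its maximal divisible subgroup $N'$
has finite index, and $c(s_* N')$ has corank at least $r$ too.
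The image of $s_* N'$ in $CH_0(X)\{p\}$ is divisible.
By Proposition \ref{vanishing} and Lemma \ref{factor},
it surjects onto $c(s_* N')$.
Hence it contains $(\Q_p/\Z_p)^{\oplus r}$.
\qed

\subsection{One-cycles on a model}
We now take $l \neq p$, and argue as in \cite{as}.
Suppose that $X$ is the generic fiber of a smooth projective scheme $\cX$
over the ring of integers of $k$.
Let $Y$ be the special fiber and $\F$ the residue field.
We need the following result.

\begin{theorem}\label{saitosato}(Saito-Sato \cite{ss}.)
For every $n$, the cycle map
$CH_1(\cX)/l^n \to H^{2d}(\cX, \Z/l^n(d))$ is bijective.
\end{theorem}

By the proper base change theorem and the vanishing of
$H^1(\F, \Alb_Y(\bar{\F})\{l\})$, this shows that
the degree on the generic fiber gives an injection
\begin{equation}\label{degree}
CH_1(\cX) \otimes \Q_l/\Z_l \hookrightarrow \Q_l/\Z_l.
\end{equation}
We also use the localization sequence
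\[ CH^d(X, 1) \overset{\partial}{\to} CH_1(Y) \to CH_1(\cX)
   \to CH_0(X) \to 0. \]
The map $\partial$ is compatible with the residue map
in \'etale cohomology.
Explicitly, put $H = H^{2d-2}(\bar{X}, \Q_l(d))
= H^{2d-2}(Y_{\bar{\F}}, \Q_l(d))$,
and let $I_k \subset G_k$ be the inertia group.
Then the class of $z \in CH^d(X, 1)$ in $H^1(k, H)$ restricts in
$H^1(I_k, H) = H(-1)$ to the cycle class of $\pm \partial z$.

\vspace{2mm}
\noindent
{\it Proof of Theorems \ref{abelian} (ii) and \ref{curves} (ii),
assuming Proposition \ref{vanishing}.}
Let $P \subset \NS(Y)$ be the group of classes
which are orthogonal to $\ker[H \to V_X]$.
Its rank $t$ is $\rho - 1$ for an abelian variety,
and $h$ for a product of curves.
Since $\reg_l = 0$, every cycle in the image of $\partial$
has intersection number zero with $P$.
Putting $I = \coker(\partial)$, we get a map $I \to \homo(P, \Z)$.
It has finite cokernel, because a non-torsion class in $\NS(Y)$
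has non-zero degree on some curve.
Thus $I$ surjects onto $\Z^{\oplus t}$.

The exact sequence $0 \to I \to CH_1(\cX) \to CH_0(X) \to 0$ yields
an exact sequence
\[ CH_0(X)\{l\} \to I \otimes \Q_l/\Z_l
   \to CH_1(\cX) \otimes \Q_l/\Z_l. \]
The second map is zero by \eqref{degree}.
Hence $CH_0(X)\{l\}$ surjects onto $(\Q_l/\Z_l)^{\oplus t}$.
If $X$ is a surface, $CH_0(X)\{l\}$ is of cofinite type,
so it also contains $(\Q_l/\Z_l)^{\oplus t}$.

Finally, let $Y$ be an abelian variety of dimension $g$.
The eigenvalues of the Frobenius on $V_l Y$ fall into $g$ pairs,
each with product $\# \F$.
So $\# \F$ is an eigenvalue on $\bigwedge^2 V_l Y$
of multiplicity at least $g$.
This multiplicity equals $\rho$ by Tate's theorem \cite{tate}.
\qed

\section{Local field}\label{localsection}

This section is devoted to the proof of Proposition \ref{norm}.
The subspace $V^\mu A$ is stable under $G_k$. We put
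\[ T^\mu A = V^\mu A \cap T_p A, \qquad M = T^\mu A \otimes T^\mu B. \]

\subsection{Surjectivity of the norm}

\begin{lemma}\label{corestriction}
Let $\Sigma^\mu \subset H^1(k, M \otimes \Q_p/\Z_p)$ be the subgroup
generated by the classes $\cre_{L/k}(a \cup \beta)$,
where $L/k$ is a finite extension,
$a \in H^0(L, T^\mu A \otimes \Q_p/\Z_p)$
and $\beta \in H^1(L, T^\mu B)$.
Then $\Sigma^\mu$ has finite index.
\end{lemma}
\begin{proof}
Put $M' = \homo(M, \Z_p(1))$ and $D = \homo(T^\mu B, \Q_p/\Z_p(1))$.
By the Tate duality, it suffices to show that
the annihilator of $\Sigma^\mu$ in $H^1(k, M')$ is finite.
Let $\xi$ belong to this annihilator.
An element $a$ as in the statement defines a $G_L$-homomorphism
$a_*: M' \to D$, and the projection formula gives
\[ \langle a_*(\xi|_L), \beta \rangle_L
   = \langle \xi, \cre_{L/k}(a \cup \beta) \rangle_k = 0
   \qquad \text{for all } \beta \in H^1(L, T^\mu B). \]
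By the Tate duality over $L$, we get $a_*(\xi|_L) = 0$ in $H^1(L, D)$.

Let $\Gamma = \gal(k_\infty/k)$ be the image of $G_k$
in the automorphism group of $T^\mu A \oplus T^\mu B \oplus \Z_p(1)$.
The group $G_{k_\infty}$ acts trivially on $M'$ and $D$,
so $\xi|_{k_\infty}$ is a homomorphism $G_{k_\infty} \to M'$.
Every $a \in T^\mu A \otimes \Q_p/\Z_p$ is defined over
a finite subextension of $k_\infty/k$.
Hence this homomorphism is killed by all the maps $a_*$,
which means that it is zero.
Therefore $\xi$ lies in the subgroup $H^1(\Gamma, M')$ of $H^1(k, M')$.

By the definition of $V^\mu$, there is an element $\gamma \in \Gamma$
which acts on $T^\mu A \oplus T^\mu B \oplus \Z_p(1)$
as a scalar $u \neq 1$.
It is central in $\Gamma$, and acts on $M'$ as $u^{-1}$.
Thus $H^1(\Gamma, M')$ is killed by $u - 1$.
It is finite, since $H^1(k, M')$ is a finitely generated $\Z_p$-module.
\end{proof}

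\subsection{The exponential map}
We recall three facts from Bloch-Kato \cite{bk} \S 3.
Let $U$ be a de Rham representation of $G_L$,
where $L$ is a finite extension of $\Q_p$.

\begin{enumerate}
\item
There is an exact sequence, functorial in $U$,
\[ D_{\mathrm{cris}}(U)^{\varphi = 1} \to D_{\dR}(U)/\Fil^0
   \overset{\exp}{\longrightarrow} H^1_e(L, U) \to 0. \]
\item
The subspace $H^1_g(L, U) \subset H^1(L, U)$ is
the annihilator of $H^1_e(L, U^*(1))$.
\item
For an abelian variety $B$, the space $H^1_g(L, V_p B)$
is spanned by the image of the Kummer map.
\end{enumerate}

\begin{lemma}\label{kummer}
The image of $\Sigma^\mu$ in
$H^1(k, T_p A \otimes T_p B \otimes \Q_p/\Z_p)$
is contained in $\Sigma(A, B)$.
\end{lemma}
\begin{proof}
Let $L, a, \beta$ be as in Lemma \ref{corestriction}.
The inertia group acts on $(V^\mu B)^*(1)$ through a finite quotient,
so that $D_{\dR} = \Fil^0$ for this representation.
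By (1) and (2), we have $H^1(L, V^\mu B) = H^1_g(L, V^\mu B)$.
By (3), a non-zero multiple of the image of $\beta$ in $H^1(L, T_p B)$
comes from $\varprojlim B(L)/p^n$.
The cokernel of $\varprojlim B(L)/p^n \to H^1(L, T_p B)$
is the Tate module of $H^1(L, B)$, which is torsion free.
Hence the image of $\beta$ itself comes from $\varprojlim B(L)/p^n$.
If $p^n a = 0$, we choose $b \in B(L)$ with
$\delta b \equiv \beta \bmod p^n$.
Then the image of $a \cup \beta$ is $a \cup \delta b$.
\end{proof}

\begin{lemma}\label{weights}
We have $D_{\mathrm{cris}}(V_p A \otimes V_p B)^{\varphi = 1} = 0$.
\end{lemma}
\begin{proof}
We may enlarge $k$ so that $A$ and $B$ have semi-stable reduction.
An element of the group in question is a morphism of $(\varphi, N)$-modules
\[ \psi: D_{\mathrm{st}}(V_p A)^* \to D_{\mathrm{st}}(V_p B). \]
The structure of these modules is given by
the rigid uniformization (see \cite{ci}).
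The Frobenius weights belong to $\{0, 1, 2\}$ on the source
and to $\{-2, -1, 0\}$ on the target.
On the source, $N$ maps the part of weight $2$ onto the part of weight $0$.
So $\psi$ kills the parts of weight $1$ and $2$,
and it kills the part of weight $0$ because it commutes with $N$.
\end{proof}

\vspace{2mm}
\noindent
{\it Proof of Proposition \ref{norm}.}
Put $U = M \otimes \Q_p$.
An open subgroup of the inertia group acts on $U$ and on $q(U)$
by the square of the cyclotomic character.
Hence $\Fil^0 D_{\dR}$ is zero for both.
The functor $D_{\dR}$ is exact and strict on de Rham representations.
It follows that the image of
\[ D_{\dR}(U) \twoheadrightarrow D_{\dR}(q(U))
   \hookrightarrow D_{\dR}(V)/\Fil^0 \]
has dimension $m [k:\Q_p]$ over $\Q_p$.
Since $q$ is split, Lemma \ref{weights} and (1) show that
the exponential map of $V$ is injective.
Thus the image of $H^1(k, U) \to H^1(k, V)$
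has dimension at least $m [k:\Q_p]$.
The kernel of $H^1(k, V) \to H^1(k, V/T)$ is a lattice,
so the image of $H^1(k, U)$ in $H^1(k, V/T)$ contains
$(\Q_p/\Z_p)^{\oplus m [k:\Q_p]}$.

On the other hand, the image of $H^1(k, U)$ in
$H^1(k, M \otimes \Q_p/\Z_p)$ is divisible.
It is therefore contained in the subgroup $\Sigma^\mu$,
which has finite index by Lemma \ref{corestriction}.
Lemma \ref{kummer} completes the proof.
\qed

\section{Finitely generated field}\label{fgsection}

In this section we prove Proposition \ref{vanishing}.
Fix $z \in CH^d(X, 1)$.
Restriction to a finite extension of $k$ is injective on $H^1(k, V_X)$,
so we are free to enlarge $k$.
We may thus assume the following.
In the case of Theorem \ref{abelian},
the polarized variety $A$ descends to a finitely generated subfield $F_1$
of $k$ which is finite over its field of moduli.
In the case of Theorem \ref{curves},
each $C_i$ descends to such a subfield $F_i$;
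then $F_1$ and $F_2$ are algebraically independent.
We choose a finitely generated subfield $F \subset k$
which contains these fields and over which $z$ is defined.

\subsection{Gauss-Manin connection}
Put $\Omega^* = \Omega^*_{F/\Q}$,
and let $\Theta$ be the space of derivations of $F$.
The de Rham counterpart of \eqref{defV} is the $F$-vector space
\[ \cV = (\textstyle\bigwedge^2 \cH)/(\text{polarization})
   \qquad \text{or} \qquad \cV = \cH_1 \otimes \cH_2, \]
where $\cH = H^1_{\dR}(A/F)$ and $\cH_i = H^1_{\dR}(C_i/F)$.
It carries the Hodge filtration
$\cV = \Fil^0 \supset \Fil^1 \supset \Fil^2$
and the Gauss-Manin connection $\nabla$.
It is a quotient of $H^{2d-2}_{\dR}(X/F)$,
in such a way that $\Fil^{d-1}$ maps to $\Fil^1$.

For $\xi \in \Theta$, let $\theta(\xi): \gr^j \to \gr^{j-1}$ be
the $F$-linear map induced by $\nabla_\xi$.
It is the cup product with the Kodaira-Spencer class of $\xi$.
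If $\omega \in \Omega^1 \otimes \Fil^j$ satisfies $\nabla \omega = 0$,
then the induced linear map $\phi: \Theta \to \gr^j$ satisfies
\begin{equation}\label{symmetry}
\theta(\xi) \phi(\xi') = \theta(\xi') \phi(\xi)
\qquad (\xi, \xi' \in \Theta).
\end{equation}
The same applies to $\cH_i$ in place of $\cV$.

We also recall a fact on monodromy.
Suppose that a smooth connected complex variety carries a family of
polarized abelian varieties, of curves, or of pairs of curves,
and that it dominates a component of the corresponding moduli space.
Then its monodromy group on $H^1$ is Zariski dense
in the symplectic group (in the product of the two symplectic groups,
in the case of pairs).

\begin{lemma}\label{exact}
If $\omega \in \Omega^1 \otimes \Fil^1 \cV$ and $\nabla \omega = 0$,
then $\omega = \nabla \alpha$ for some $\alpha \in \Fil^2 \cV$.
\end{lemma}
\begin{proof}
Steps 1 and 2 treat abelian varieties,
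and Steps 3 and 4 treat products of curves.

\vspace{2mm}
\noindent
{\it Step 1: Reduction to $\Fil^2$.}
Put $E = \Fil^1 \cH$. Using the polarization, we identify
\[ \gr^2 \cV = \textstyle\bigwedge^2 E, \qquad
   \gr^1 \cV = \End(E^*)/F, \qquad
   \gr^0 \cV = \bigwedge^2 E^*. \]
As $A$ is generic, the Kodaira-Spencer map
$\kappa: \Theta \to \Sym^2 E^*$ is surjective.
For $v \in E^*$, the action of $v^2 \in \Sym^2 E^*$ is given
(up to a sign which plays no role) by
\[ \theta(v^2) \alpha = \iota_v \alpha \otimes v
   \quad (\alpha \in \textstyle\bigwedge^2 E), \qquad
   \theta(v^2) u = v \wedge u(v) \quad (u \in \End(E^*)). \]
Here $\iota_v$ is the contraction, and $\lambda \otimes v$ denotes
the endomorphism $w \mapsto \lambda(w) v$.
In $\gr^2$ as well as in $\gr^1$,
an element killed by all the $\theta(v^2)$ is zero.
Hence a map $\phi$ satisfying \eqref{symmetry} with $j = 1$ or $2$
vanishes on $\ker(\kappa)$, and we regard it as a map on $\Sym^2 E^*$.

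Let $\phi: \Sym^2 E^* \to \gr^1 \cV$ be induced by $\omega$.
For $w \neq 0$, choose $u_w \in \End(E^*)$ lifting $\phi(w^2)$.
Then \eqref{symmetry} reads
\begin{equation}\label{wedge}
v \wedge u_w(v) = w \wedge u_v(w).
\end{equation}
Multiplying by $w$, we find $u_w(v) \in Fv + Fw$ for all $v \notin Fw$.
Since $\dim(E^*/Fw) \geq 2$, the map $E^* \to E^*/Fw$ induced by $u_w$
is a scalar multiple of the projection.
After changing the lift, we can write
$u_w = \lambda_w \otimes w$ with $\lambda_w \in E$.
Put $\lambda_0 = 0$.
Now \eqref{wedge} says that $\lambda_w(v) = -\lambda_v(w)$
whenever $v$ and $w$ are linearly independent.
The right hand side is linear in $w$,
and the complement of finitely many lines spans $E^*$.
It follows that $w \mapsto \lambda_w$ is linear,
and then that the form $\lambda_w(v)$ is alternating.
So there is $\alpha \in \bigwedge^2 E$ with
$\phi(w^2) = \theta(w^2) \alpha$ for all $w$.
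The squares span $\Sym^2 E^*$, and hence
$\omega - \nabla \alpha \in \Omega^1 \otimes \Fil^2 \cV$.

\vspace{2mm}
\noindent
{\it Step 2: A closed form with values in $\Fil^2$ is zero.}
Let $\phi: \Sym^2 E^* \to \bigwedge^2 E$ be the map given by such a form.
By \eqref{symmetry}, the endomorphism
\[ \iota_v \phi(w^2) \otimes v - \iota_w \phi(v^2) \otimes w \]
is a scalar. Its rank is at most $2 < g$, so it is zero.
Thus $\iota_v \phi(w^2) = 0$ for all $v \notin Fw$, and $\phi = 0$.
This proves the lemma for abelian varieties.

\vspace{2mm}
\noindent
{\it Step 3: Three facts on a generic pair.}
Choose a transcendence basis of $F$ containing
transcendence bases of $F_1$ and $F_2$.
Let $\Omega'$ be spanned by the differentials of
the chosen basis of $F_1$,
and $\Omega''$ by the differentials of the remaining elements.
Accordingly we write $\Theta = \Theta' \oplus \Theta''$
and $\nabla = \nabla' + \nabla''$.
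A basis of $\cH_1$ defined over $F_1$ is killed by $\nabla''$,
and a basis of $\cH_2$ defined over $F_2$ is killed by $\nabla'$.
We claim the following.

\begin{quote}
(a) A $\nabla'$-closed element of $\Omega' \otimes \Fil^1 \cH_1$ is zero.

\noindent
(b) An element of $\cH_1$ killed by $\nabla'$ is zero.

\noindent
(c) The map $\theta_2: \Fil^1 \cH_2 \to \Omega'' \otimes \gr^0 \cH_2$
induced by $\nabla''$ is injective.
\end{quote}

For (a) and (c), which only involve the linear maps $\theta$,
we extend scalars to an algebraic closure of $F$.
A point $P$ of $C_i$, together with a local parameter,
gives evaluation maps $v_P$ on $H^0(C_i, \Omega^1)$
and $\xi_P$ on $H^0(C_i, (\Omega^1)^{\otimes 2})$.
By the Serre duality, $v_P \in \gr^0 \cH_i$ and
$\xi_P \in H^1(C_i, T_{C_i})$, and the cup product with $\xi_P$
sends $x \in \Fil^1 \cH_i$ to $v_P(x) v_P$.
The classes $\xi_P$ span $H^1(C_i, T_{C_i})$.
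Since the pair is generic, the Kodaira-Spencer map
$\Theta' \to H^1(C_1, T_{C_1})$ is bijective,
and $\Theta'' \to H^1(C_2, T_{C_2})$ is surjective.
The latter gives (c).
For (a), the identity \eqref{symmetry} becomes
\[ v_P(\phi(\xi_Q))\, v_P = v_Q(\phi(\xi_P))\, v_Q. \]
Fix $Q$. As $g_1 \geq 2$, the vectors $v_P$ and $v_Q$ are
linearly independent for all but finitely many $P$.
The differential $\phi(\xi_Q)$ vanishes at all such $P$, so it is zero.

For (b), spread out $C_1$ and the given element over
a smooth variety with function field $F$.
Give general complex values to the members of the transcendence basis
that do not belong to $F_1$.
Each component of the resulting subvariety dominates $M_{g_1}$,
and on it our element is a flat section of $H^1$.
It is invariant under monodromy, hence zero.

\vspace{2mm}
\noindent
{\it Step 4: The case of a product of curves.}
Write $\omega = \omega' + \omega''$. The condition $\nabla \omega = 0$ gives
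\begin{equation}\label{closed}
\nabla' \omega' = 0, \qquad \nabla' \omega'' + \nabla'' \omega' = 0.
\end{equation}
The projection $\pi: \cV \to \cH_1 \otimes \gr^0 \cH_2$ commutes with
$\nabla'$, and maps $\Fil^1 \cV$ into $\Fil^1 \cH_1 \otimes \gr^0 \cH_2$.
By (a) and the first equation, we have $\pi \omega' = 0$;
that is, $\omega'$ takes values in $\cH_1 \otimes \Fil^1 \cH_2$.
Applying $\pi$ to the second equation, we obtain
\begin{equation}\label{mixed}
\nabla' \pi \omega'' = \pm (1 \otimes \theta_2) \omega'.
\end{equation}
The map $\theta_2$ is defined over $F_2$,
so $\coker(\theta_2)$ has a basis killed by $\nabla'$.
By \eqref{mixed}, the image of $\pi \omega''$ in
$\cH_1 \otimes \coker(\theta_2)$ is killed by $\nabla'$.
It is zero by (b).
Since $\pi \omega''$ lies in
$\Fil^1 \cH_1 \otimes \Omega'' \otimes \gr^0 \cH_2$, there is
$\alpha \in \Fil^1 \cH_1 \otimes \Fil^1 \cH_2 = \Fil^2 \cV$ such that
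\[ \pi \omega'' = (1 \otimes \theta_2) \alpha = \pi \nabla'' \alpha. \]
The form $\omega - \nabla \alpha$ still satisfies
the hypotheses of the lemma.
We may therefore assume $\pi \omega'' = 0$.
Then \eqref{mixed} and (c) show $\omega' = 0$.
By \eqref{closed} we get $\nabla' \omega'' = 0$,
and (b) shows $\omega'' = 0$.
\end{proof}

\subsection{Proof of Proposition \ref{vanishing}}
Choose a smooth affine integral $\Q$-scheme $S$ with function field $F$,
such that $X$ (with its polarization or its product structure)
extends to a smooth projective $S$-scheme $X_S$,
and $z$ extends to an element of $CH^d(X_S, 1)$.
We saw in \S \ref{review} that the class of $z$
vanishes on the geometric generic fiber.
Hence its classes in de Rham, Betti and $l$-adic cohomology of $X_S$
lie in the first step of the Leray filtration.
They give classes in $H^1$ of $S$ with coefficients in $H^{2d-2}$
of the fibers, which correspond to each other
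under the comparison maps.

The de Rham class of $z$ is defined by logarithmic $d$-forms,
so it comes from the hypercohomology group
$H^{2d-1}(X_S, \Omega^{\geq d}_{X_S/\Q})$.
We filter $\Omega^{\geq d}_{X_S/\Q}$ by the degree in $\Omega^*_{S/\Q}$,
as in Katz-Oda \cite{ko}.
The resulting spectral sequence has
\[ E_1^{a, b} = \Gamma(S, \Omega^a_{S/\Q} \otimes
   \Fil^{d-a} H^b_{\dR}(X_S/S)), \qquad d_1 = \nabla. \]
It maps to the Leray spectral sequence for de Rham cohomology,
injectively on the $E_1$-terms.
Hence the component of our class in $E_1^{0, 2d-1}$ vanishes,
and the class of $z$ in $H^1_{\dR}(S, H^{2d-2}_{\dR})$ is represented by
a closed form with values in $\Fil^{d-1}$.
Its image in $\Omega^1 \otimes \Fil^1 \cV$ is exact by Lemma \ref{exact}.
After shrinking $S$, we may assume that it is exact on $S$.

The Betti class of $z$ with coefficients in
the corresponding local system on $S(\C)$ is then zero.
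By the comparison theorem, the $l$-adic class of $z$ in
$H^1(\pi_1(S), V_X)$ restricts to zero on
the geometric fundamental group $\pi_1^{geo}(S)$.
By the Zariski density of the monodromy,
$V_X$ has no non-zero invariants under $\pi_1^{geo}(S)$.
The inflation-restriction sequence now shows that
the class of $z$ in $H^1(\pi_1(S), V_X)$ is zero.
Its pull-back along $G_k \to \pi_1(S)$ is $\reg_l(z)$,
and the proposition follows.
\qed

\subsection{Examples}\label{examples}
We prove Corollary \ref{existence}.
Let $\mathcal{M}$ be the moduli stack of
principally polarized abelian varieties of dimension $g$,
or that of pairs of stable curves of genera $g_1, g_2$
(with a marked point in genus one).
It is smooth over $\Z$, with irreducible generic fiber.
Any $\F_p$-point of $\mathcal{M}$ lifts to an $\F_p$-point
of a smooth chart.
\'Etale coordinates identify the set of $\Z_p$-points
of the chart above this point with $(p\Z_p)^n$.
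Taking a point with algebraically independent coordinates, we see that
{\it every $\F_p$-point of $\mathcal{M}$ has a lift to $\Z_p$
whose fiber over $\Q_p$ is generic}.

Let $E_0$ be an ordinary elliptic curve over $\F_p$.
For (i), we lift $E_0^g$ with the product polarization
and apply Theorem \ref{abelian}.
For (ii), we lift a pair of stable curves over $\F_p$
all of whose components are rational.
The Jacobians of the lifts have toric reduction,
and Theorem \ref{curves} (i) applies.
Note that a divisible subgroup of $CH_0(X)$ lies in $T(X)$,
since $\Z$ and $\Alb_X(k)$ have no non-zero divisible subgroup.

For (iii), write $E_0$ as $y^2 = u(x)$ with $u$ a monic cubic.
After a translation we may assume $u(0) \neq 0$.
(The only exception would be $u = x^3 - x$ with $p = 3$,
but this curve is supersingular.)
The curve $C_0: y^2 = u(x^2)$ has genus two,
has a rational point at infinity, and maps onto $E_0$.
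Let $(C, E)$ be a generic lift of $(C_0, E_0)$,
and let $J$ be the Jacobian of $C$.
Then $f(J)$, $f(E)$ and $h$ are all positive.
By Theorem \ref{curves}, the group
$K(\Q_p; J, E) \cong T(C \times E)$ contains
$\Q_l/\Z_l$ for every prime $l$. This completes the proof.

\vspace{2mm}
In the totally degenerate case, one can say precisely
where the analogy with $K_2(k)$ breaks down.

\begin{corollary}
Let $(C_1, C_2)$ be as in Theorem \ref{curves}.
Suppose that $C_i(k)$ is non-empty and that
$J_i$ has split toric reduction, with uniformization
$u_i: (\bar{k}^*)^{g_i} \to J_i(\bar{k})$, for $i = 1, 2$.
Then there is no homomorphism
$K_2(k)^{\oplus g_1 g_2} \to T(C_1 \times C_2)$ such that
\[ (\nrm_{L/k} \{x_i, y_j\})_{i, j} \mapsto
   \nrm_{L/k}(u_1(x) \times u_2(y)) \]
for all finite extensions $L/k$ and all
$x \in (L^*)^{g_1}$, $y \in (L^*)^{g_2}$.
\end{corollary}
\begin{proof}
Here $T^\mu J_i = \Z_p(1)^{\oplus g_i}$.
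In Lemmas \ref{corestriction} and \ref{kummer},
the point $a$ is $u_1(x)$ for a tuple $x$ of roots of unity,
and by the Kummer theory we may take $b = u_2(y)$.
The element constructed from $a$ and $b$ in Lemma \ref{symbollemma}
(with $e = 1$) maps to $\pm \nrm_{L/k}(a \times b)$
in $CH_0(C_1 \times C_2)$.
By the proof of Proposition \ref{norm},
the images under $c$ of these elements generate an infinite group.
By Proposition \ref{vanishing} and Lemma \ref{factor},
so do the cycles $\nrm_{L/k}(a \times b)$.
But the symbols $\nrm_{L/k} \{x_i, y_j\}$ are torsion,
and $K_2(k)$ has finite torsion \cite{merkurjev}.
\end{proof}

\end{document}
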